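\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\RR}{\mathbb R}
\newcommand{\pat}{\partial_t}
\newcommand{\pax}{\partial_x}
\newcommand{\pay}{\partial_y}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{defi}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\title{Confined porous media flow: generic breakdown of the stable regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider buoyancy-driven flow in a horizontal porous strip with impermeable walls. In deep water, small, smooth and localized perturbations of the linear stable stratification remain smooth and stable for all time. We prove that the opposite is generic in the strip. For an open and dense set of smooth stably stratified densities, which contains arbitrarily small perturbations of the rest state, the solution blows up or overturns in finite time. For the confined Muskat problem we prove that every classical solution touching a wall has a finite lifespan, with a bound that does not depend on its slope.
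\end{abstract}

\section{Introduction}

This paper concerns the effect of impermeable walls on an incompressible fluid moving under gravity in a porous medium, such as an aquifer between two layers of rock. The velocity $v$, the pressure $p$ and the density $\rho$ are related by Darcy's law. We normalize the viscosity, the permeability and gravity to one, and the medium to the strip $S=\RR\times(0,\pi)$. The equations are then
\begin{equation}\label{ipm}
\left\{\begin{array}{ll}
\pat\rho+v\cdot\nabla\rho=0,\qquad v=-\nabla p-\rho e_2,\qquad \nabla\cdot v=0&\text{in }S,\\
v_2=0&\text{on }y=0\text{ and }y=\pi .
\end{array}\right.
\end{equation}
We call $\{y=0\}$ the floor and $\{y=\pi\}$ the ceiling. The same system in $\RR^2$ is the \emph{deep water regime}. A density is \emph{stable} if it satisfies the Rayleigh--Taylor condition
\begin{equation}\label{RT}
y\mapsto\rho(x,y)\ \text{ is nonincreasing for every }x.
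\end{equation}
A solution \emph{overturns} when it ceases to satisfy \eqref{RT}.

We treat two kinds of densities. In the \emph{Muskat problem} the density takes two values,
\begin{equation}\label{sharp}
\rho=\mathbf 1_{\{y<f(x,t)\}},\qquad 0\le f\le\pi,\qquad f\to h\in(0,\pi)\ \text{ as }|x|\to\infty,
\end{equation}
and the rest state is $\rho_s=\mathbf 1_{\{y<h\}}$. In the \emph{smoothly stratified} problem
\begin{equation}\label{smooth}
\rho=\rho_s(y)+\theta,\qquad \rho_s\in C^\infty[0,\pi],\qquad \rho_s(0)=0,\qquad -1\le\rho_s'\le-\gamma<0,
\end{equation}
and $\theta$ decays as $|x|\to\infty$. Every smooth profile with negative derivative takes this form after adding a constant and rescaling density and time.

C\'ordoba, Granero-Belinch\'on and Orive \cite{CGO} compared the Muskat problem in the strip with the deep water problem, and argued that the walls make it more singular. They gave numerical evidence of curves with a vertical tangent that overturn in the strip but not in deep water. A computer-assisted proof is in \cite{GG}. Like the turning waves of \cite{CCFGL}, these examples start very close to the unstable regime. Global solutions are known for slopes less than one in deep water \cite{Cam}, and under smallness conditions in the strip \cite{Gra}. Zlato\v s developed a local theory for interfaces that touch the boundary \cite{Z1}. He proved that on the half-plane such interfaces become singular in finite time if their slope is at most $3/10$ \cite{Z2}. That proof rests on a maximum principle for the slope. He suggested that some version of it might apply to smooth densities on the half-plane or in strips.

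For smooth densities, Elgindi \cite{E} proved that $\rho_s=-y$ is asymptotically stable in deep water; see \cite{BCSW,LL} for recent sharp versions. In a periodic channel, stability holds for perturbations that satisfy vanishing conditions on the walls \cite{CCL,P,BMN}. Kiselev and Yao \cite{KY} proved that derivatives of certain solutions must grow without bound if these solutions are global. Finite-time blow-up from smooth data was obtained with a force in \cite{CM,ABC}, and without a force on the torus by Zheng \cite{Zh} and Dai \cite{D}. These works construct particular solutions out of infinitely many oscillating layers.

Our main result, proved in Section \ref{sec:generic}, shows that in the strip finite-time breakdown is the typical behaviour. Suppose that there are points $x_1<x_2$ such that the initial density on the floor satisfies
\begin{equation}\label{W}
m:=\max\{\rho_0(x_1,0),\rho_0(x_2,0)\}<0,\qquad M:=\max_{x_1\le x\le x_2}\rho_0(x,0)>m,\qquad M\ne0 .
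\end{equation}
In words, the floor density has two dips below its value at infinity. We prove that
\begin{center}
\emph{every smooth stable datum satisfying \eqref{W} blows up or overturns in finite time.}
\end{center}
Condition \eqref{W} is open and dense in every Sobolev space $H^k(S)$, $k\ge3$, and it involves no lower bound on the size of $\theta_0$. So a stratification that is asymptotically stable in deep water breaks down in the strip under generic, arbitrarily small, smooth perturbations. To our knowledge, finite-time breakdown was not previously known for any smooth data arbitrarily close to a strictly stable rest state in such norms.

In Section \ref{sec:muskat} we turn to interfaces that reach a wall, which is the \emph{large amplitude regime} of \cite{CGO}. We prove that every classical solution in this regime has a finite lifespan. The bound depends only on $h$ and $\|f_0-h\|_{L^2}$, and no condition on the slope is needed. In Section \ref{sec:growth} we consider smooth data with a single dip, for which \eqref{W} may fail. If the floor density is nonpositive and not identically zero, a solution that stayed smooth and stable would have to satisfy
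\[
\sup_{t\le T}\|\nabla\rho(t)\|_{L^\infty}\ge\exp\exp\big(cT^{1/24}\big)
\]
for all large $T$. Section \ref{sec:shallow} treats the shallow limit of \eqref{ipm}, where overturning is impossible and every dip produces a true singularity.

The idea of playing the decay of potential energy against a topological constraint is due, for this system, to Kiselev and Yao \cite{KY} and Zlato\v s \cite{Z2}. We add two observations, which replace the maximum principle for the slope. First, as long as \eqref{RT} holds, the vertical segment above a light point of the floor cannot be crossed by heavier fluid. This gives a continuum of conserved quantities. Second, Darcy's law integrated along vertical lines shows that thin columns of light fluid drain at an exponential rate (Lemma \ref{drain}). We iterate this estimate in the manner of De Giorgi. That thin fingers rise at a speed equal to their density contrast is familiar from Otto's relaxed model \cite{O}.

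We stress what is not proved. For the full system \eqref{ipm} we do not decide which of the two alternatives, blow-up or overturning, occurs first. In this respect the conclusion of \cite{Z2}, which excludes overturning for slopes at most $3/10$ on the half-plane, is stronger than that of our Theorem \ref{muskat}.

\begin{rem}
We write $X=(x,y)$, $\xi=(\xi_1,\xi_2)$ and $\nabla^\perp=(-\pay,\pax)$. In both problems $\theta=\rho-\rho_s$. The symbol $\|\cdot\|_r$ denotes an $L^r$ norm, and $|A|$ is the length or area of a set $A$.
\end{rem}

\section{The equations in the strip}

The Dirichlet Green function of $S$ is
\[
G(X,\xi)=\frac1{4\pi}\log\frac{\cosh(x-\xi_1)-\cos(y-\xi_2)}{\cosh(x-\xi_1)-\cos(y+\xi_2)} ,
\]
and we denote the corresponding integral operator by $\Delta^{-1}$. A density depending only on $y$ is balanced by the hydrostatic pressure. Hence Darcy's law and the boundary conditions give
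\begin{equation}\label{darcy}
v=-\nabla q-\theta e_2=\nabla^\perp\Psi,\qquad q=-\pay\Delta^{-1}\theta,\qquad \Psi=-\pax\Delta^{-1}\theta .
\end{equation}
The function $q$ is the deviation from the hydrostatic pressure. For a bounded function $\vartheta$ we write $q[\vartheta]=-\pay\Delta^{-1}\vartheta$ and
\[
\|\vartheta\|_*=\Big\|\int_0^\pi|\vartheta(\cdot,y)|\,dy\Big\|_{L^2(\RR)} .
\]

\begin{lem}\label{kernel}
Let $q=q[\vartheta]$. The following estimates hold with an absolute constant $C$.
\begin{enumerate}
\item[(a)] $\|q\|_\infty\le C\|\vartheta\|_\infty$, and $|q(X)-q(X')|\le C\|\vartheta\|_\infty\, d\log(10/d)$ if $d=|X-X'|\le\pi$.
\item[(b)] If $\vartheta$ vanishes outside a set $A$, then
\[
|q(X)|\le C\|\vartheta\|_\infty\Big(\int_Ae^{-|x-\xi_1|/2}d\xi\Big)^{1/2},\qquad
|\nabla q(X)|\le \frac{C\|\vartheta\|_\infty|A|}{\operatorname{dist}(X,A)^{2}} .
\]
In particular $\|q\|_\infty\le C\|\vartheta\|_\infty|A|^{1/2}$.
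\item[(c)] If $\vartheta=0$ for $y<r\le\pi$, then $|\nabla q|\le C\|q\|_\infty/r$ for $y\le r/2$.
\item[(d)] $\|q\|_2\le C\|\vartheta\|_*$.
\end{enumerate}
\end{lem}

\begin{proof}
The denominator in the formula for $G$ is at least the numerator, which is at least $c|X-\xi|^2$. Differentiating the formula, we find that $K=-\pay G$ satisfies
\[
|K(X,\xi)|\le C\frac{e^{-|x-\xi_1|/2}}{|X-\xi|},\qquad |\nabla_XK(X,\xi)|\le C\frac{e^{-|x-\xi_1|/2}}{|X-\xi|^2}.
\]
The first bound in (a) and the gradient bound in (b) follow at once. For the second bound in (a), split the integral at $|X-\xi|=2d$. For the first bound in (b), splitting at $|X-\xi|=R$ gives
\[
\int_A|K|\,d\xi\le CR+\frac CR\int_Ae^{-|x-\xi_1|/2}d\xi,
\]
and we optimize in $R$.

In case (c), $\Delta^{-1}\vartheta$ is harmonic in $0<y<r$ and vanishes on the floor. By reflection $q$ extends to an even harmonic function in $|y|<r$, and the interior gradient estimate applies.

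For (d), take $\phi\in C_c^\infty(S)$ and put $Z=\Delta^{-1}\pay\phi$. Then
\begin{equation}\label{dual}
\int_Sq\phi=\int_S\vartheta Z,\qquad\|\nabla Z\|_2\le\|\phi\|_2 .
\end{equation}
Since $\sup_y|Z|^2\le\pi\int_0^\pi|\pay Z|^2dy$, the first integral is at most $\sqrt\pi\,\|\vartheta\|_*\|\phi\|_2$.
\end{proof}

\begin{defi}
A \emph{smooth solution} on $[0,T]$ is a solution of \eqref{ipm} of the form \eqref{smooth}, with $\theta\in C([0,T];H^3(S))$ and $v$ given by \eqref{darcy}.

A \emph{Muskat solution} on $[0,T]$ is a density of the form \eqref{sharp} such that $f-h\in L^\infty(0,T;H^1(\RR))$ and
\begin{equation}\label{contour}
\pat f=\pax\big[\Psi(x,f(x,t),t)\big]
\end{equation}
in the sense of distributions. It is \emph{classical} if in addition $f\in C^1(\RR\times[0,T])$ and $\pax^2f$ is bounded.
\end{defi}

Since $\|v\|_{H^3}\le C\|\theta\|_{H^3}$, the usual energy method (see \cite{CGaO} for the plane) gives a unique smooth solution for each $\theta_0\in H^3(S)$. It continues as long as its $H^3$ norm stays bounded, and we say that it \emph{blows up} if its lifespan is finite. For a smooth solution $v$ is Lipschitz up to the walls. Its flow preserves area, the density and each wall.

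For a classical Muskat solution, \eqref{contour} is the contour equation of \cite{CGO}. In our coordinates it reads
\begin{equation}\label{contour2}
\pat f(x)=\frac1{4\pi}\text{P.V.}\!\int_\RR\Big[\big(\pax f(x)-\pax f(x-\eta)\big)\Xi_-+\big(\pax f(x)+\pax f(x-\eta)\big)\Xi_+\Big]d\eta,
\end{equation}
where $\Xi_\pm=\sinh\eta\,/\big(\cosh\eta-\cos(f(x)\pm f(x-\eta))\big)$.

For any Muskat solution, $\Delta\Psi=-\pax\rho$ with $\Psi\in H^1_0(S)$, so $\Psi(x,f)\in L^2(\RR)$ and $\pat f\in L^\infty(0,T;H^{-1})$. Thus $f-h$ is continuous in time with values in $L^2$, and weakly continuous with values in $H^1$. We may therefore test \eqref{contour} with Lipschitz functions of $f$. This gives the conservation of mass in weak form, as well as the energy identity below.

\begin{prop}\label{energy}
Smooth solutions and Muskat solutions satisfy, respectively,
\[
\|\theta(t)\|_2^2+2\int_0^t\|v\|_2^2\,dt'\le\frac1\gamma\|\theta_0\|_2^2,\qquad
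\|f(t)-h\|_2^2+2\int_0^t\|v\|_2^2\,dt'=\|f_0-h\|_2^2 .
\]
\end{prop}

\begin{proof}
In the smooth case, extend $\rho_s$ to $\RR$ with the same bounds on $\rho_s'$ and set
\[
e(\rho,y)=\int_{\rho_s(y)}^\rho\big(y-\rho_s^{-1}(\lambda)\big)d\lambda .
\]
Then $\theta^2/2\le e\le\theta^2/(2\gamma)$ and $(\pat+v\cdot\nabla)e=v_2\theta$. As $v$ is orthogonal to $\nabla q$, formula \eqref{darcy} gives $\frac d{dt}\int_Se=\int_Sv_2\theta=-\|v\|_2^2$. In the Muskat case,
\[
\frac12\frac d{dt}\|f-h\|_2^2=-\int_\RR\Psi(x,f)\,\pax f\,dx=-\langle\pax\rho,\Psi\rangle=-\|\nabla\Psi\|_2^2 .\qedhere
\]
\end{proof}

\section{Common results for smooth and sharp stratifications}

The two lemmas of this section hold for both kinds of solutions.

\subsection{Relaxation of the pressure}

By Proposition \ref{energy} and the transport of $\rho$, the quantities $\|\rho\|_\infty$, $\|\theta\|_\infty$, $\|\theta\|_*$ and $\int_0^T\|v\|_2^2\,dt$ are bounded independently of time. The bound depends only on $\gamma$, $\|\rho_0\|_\infty$ and $\|\theta_0\|_2$ for smooth solutions, and only on $\|f_0-h\|_2$ for Muskat solutions. The constants in the next lemma have the same dependence. Condition \eqref{RT} is not used here.

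\begin{lem}\label{relax}
For every solution on $[0,T]$,
\begin{equation}\label{qv}
\|q(t)\|_\infty\le C\|v(t)\|_2^{1/4}.
\end{equation}
If $T\ge10$, there is an interval $[t_0,t_0+10]\subset[0,T]$ on which
\begin{equation}\label{P}
\|q(t)\|_\infty\le P:=C_1T^{-1/8}.
\end{equation}
\end{lem}

\begin{proof}
By Lemma \ref{kernel}, $q$ is bounded in $C^{1/2}$ and in $L^2$. Let $J\subset(0,\pi)$ be an interval of length $d\le1$, and let $\Pi(x)=d^{-1}\int_Jq\,dy$. Since $\pax q=-v_1$,
\[
\|\Pi\|_\infty^2\le\|\Pi\|_2\|\Pi'\|_2\le d^{-1}\|q\|_2\|v\|_2 .
\]
Hence $\|q\|_\infty\le Cd^{1/2}+Cd^{-1/2}\|v\|_2^{1/2}$. If $\|v\|_2\le1$ we take $d=\|v\|_2^{1/2}$. Otherwise \eqref{qv} follows from the boundedness of $q$.

The interval $[0,T]$ contains at least $T/20$ intervals of length $10$ with disjoint interiors. On one of them, $I$, we have $\int_I\|v\|_2^2\,dt\le C/T$. By \eqref{qv} there is $t'\in I$ with $\|q(t')\|_\infty\le CT^{-1/8}$. With $\phi$ and $Z$ as in \eqref{dual}, conservation of mass gives
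\[
\Big|\frac d{dt}\int_Sq\phi\Big|=\Big|\int_S\rho v\cdot\nabla Z\Big|\le C\|v\|_2\|\phi\|_2 .
\]
Thus $\|q(t)-q(t')\|_2\le CT^{-1/2}$ for $t\in I$. A function $u$ bounded in $C^{1/2}(S)$ satisfies $\|u\|_\infty\le C\|u\|_2^{1/3}$. Therefore $\|q(t)-q(t')\|_\infty\le CT^{-1/6}$, which proves \eqref{P}.
\end{proof}

\subsection{Drainage of light columns}

Consider a solution satisfying \eqref{RT}. Let $E(t)=\{y>f(x,t)\}$ for a Muskat solution. For a smooth solution, let $E(t)=\{\rho(t)<\lambda\}$ for some level $\lambda$. In both cases $E(t)$ is the part of $S$ above a graph $y=F(x,t)$. Its width at height $y$ is
\[
W(y,t)=\big|\{x:\ F(x,t)<y\}\big| ,
\]
which is nondecreasing in $y$.

\begin{lem}\label{drain}
Let $g>0$ and $0<4s\le r<\pi$, with $r<h$ in the Muskat case. Assume that for $t_0\le t\le t_1$ we have $W(r,t)\le\overline W$, that $\theta\le-g$ on $E(t)\cap\{y<r\}$, and that
\begin{equation}\label{modulus}
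|q(x,y',t)-q(x,y,t)|\le\frac g4\big(s+|y'-y|\big)\qquad\text{for all }x\in\RR,\ \ y,y'\in[0,r].
\end{equation}
Then
\[
W(r/2,t)\le4e^{-r/(2s)}\,\overline W\qquad\text{for }t_0+2r/g\le t\le t_1 .
\]
\end{lem}

\begin{proof}
Put $N=r/s$, $\varphi(y)=(e^{-y/s}-e^{-N})_+$ and $\mathcal M(t)=\int_{E(t)}\varphi$. The set $E(t)\cap\{y<r\}$ is bounded, uniformly in $t$, because $\theta$ (respectively $f-h$) vanishes at infinity. Since $E(t)$ is transported by $v$,
\[
\mathcal M'(t)=\int_{E(t)}v_2\varphi'=-\frac1s\int_{\{F<r\}}\Big(\int_F^rv_2\,e^{-y/s}dy\Big)dx .
\]
Fix $x$ with $F<r$ and use $v_2=-\theta-\pay q$. The buoyancy term gives
\[
\int_F^r(-\theta)e^{-y/s}dy\ge gs\,\varphi(F).
\]
For the pressure term let $Q(y)=q(x,y)-q(x,F)$. By \eqref{modulus}, $Q\le\widetilde Q:=\frac g4(s+y-F)$ on $[F,r]$. Integrating by parts twice,
\begin{align*}
\int_F^r\pay q\,e^{-y/s}dy&=Q(r)e^{-N}+\frac1s\int_F^rQe^{-y/s}dy
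\le\widetilde Q(r)e^{-N}+\frac1s\int_F^r\widetilde Qe^{-y/s}dy\\
&=\widetilde Q(F)e^{-F/s}+\frac g4\int_F^re^{-y/s}dy\le\frac{gs}2\big(\varphi(F)+e^{-N}\big).
\end{align*}
As $\int_F^r\varphi\,dy\le s\varphi(F)$, we obtain
\[
\mathcal M'\le-\frac g2\int_\RR\varphi(F)\,dx+\frac g2e^{-N}\overline W\le-\frac g{2s}\mathcal M+\frac g2e^{-N}\overline W .
\]
Moreover $\mathcal M(t_0)\le s\overline W$. So $\mathcal M(t)\le2se^{-N}\overline W$ for $t\ge t_0+2r/g$. On the other hand, since $N\ge4$,
\[
\mathcal M(t)\ge W(r/2,t)\int_{r/2}^r\varphi\,dy=W(r/2,t)\,s\Big(e^{-N/2}-\big(1+\tfrac N2\big)e^{-N}\Big)\ge\frac s2e^{-N/2}W(r/2,t).
\]
The two bounds together give the result.
\end{proof}

\section{Differences with the deep water regime}

Every result in this section comes from the fact that fluid on a wall stays on that wall.

\subsection{Generic breakdown of the stable regime}\label{sec:generic}

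We measure the failure of \eqref{RT} by the largest density inversion,
\[
\mathcal I(t)=\sup\big\{\rho(x,y',t)-\rho(x,y,t):\ x\in\RR,\ 0\le y\le y'\le\pi\big\}.
\]
Condition \eqref{RT} holds if and only if $\mathcal I(t)=0$.

\begin{thm}\label{main}
Let $\rho_s$ be as in \eqref{smooth}, and let $\rho_0=\rho_s+\theta_0$, $\theta_0\in H^3(S)$, satisfy \eqref{RT} and \eqref{W}. Then there are $T_0<\infty$ and $\kappa>0$ such that either the solution blows up at a time $T^*\le T_0$, or $\mathcal I(t)>\kappa$ for some $t\le T_0$.

For every integer $k\ge3$, the data satisfying \eqref{W} form an open and dense subset of
\[
\mathcal S_k=\Big\{\theta_0\in H^k(S):\ \sup_S\pay(\rho_s+\theta_0)<0\Big\}.
\]
In particular, they include smooth compactly supported perturbations of $\rho_s$ that are arbitrarily small in $H^k$.
\end{thm}

\begin{proof}
\emph{Step 1: choice of the constants.} For $\lambda\in\RR$ define
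\[
H_\lambda(x,t)=|\{y:\rho(x,y,t)>\lambda\}|,\qquad H^*_\lambda=|\{y:\rho_s(y)>\lambda\}|,\qquad A_\lambda=\int_{x_1}^{x_2}H_\lambda(x,0)\,dx .
\]
We have $H_\lambda^*>0$ if and only if $\lambda<0$. Since $\rho_0$ is continuous and stable, $A_\lambda>0$ if and only if $\lambda<M$.

Let $\lambda_2=\min\{M,0\}$ and fix $\lambda_1\in(m,\lambda_2)$. We write $A_i$ and $H_i^*$ for the values at $\lambda_i$. Both $A_1$ and $H_1^*$ are positive. Because $M\neq0$, exactly one of $A_2$ and $H_2^*$ vanishes. Therefore
\[
D:=A_1H_2^*-A_2H_1^*\ne0 .
\]
Put $\overline w=2(A_1+1)/H_1^*$, and choose $\delta>0$ and $\kappa>0$ with
\begin{equation}\label{choice}
\delta\le\min\{1,H_1^*/4\},\qquad2\pi\delta(2\overline w+1)<|D|,\qquad\kappa=\min\{\lambda_1-m,\ \gamma\delta/2\}.
\end{equation}
Assume from now on that the solution exists on $[0,T]$ and that $\mathcal I\le\kappa$ there. We shall bound $T$.

\emph{Step 2: conserved areas.} Let $x_1(t)<x_2(t)$ be the trajectories on the floor issued from $x_1$ and $x_2$. The density at these points is at most $m$. Since $\mathcal I\le\kappa$, we have $\rho\le m+\kappa\le\lambda_1$ on the two vertical segments $\{x=x_j(t)\}$. A particle of density greater than $\lambda_1$ can thus never meet these segments. It lies between them either for all $t$ or for no $t$. The flow preserves area, so
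\begin{equation}\label{areas}
\int_{x_1(t)}^{x_2(t)}H_{\lambda_i}(x,t)\,dx=A_i\qquad\text{for }i=1,2\text{ and }0\le t\le T .
\end{equation}

\emph{Step 3: slow flows are nearly at rest in most columns.} We claim that if $\|q(t)\|_\infty\le\gamma\delta^2/8$, then for every $\lambda$
\begin{equation}\label{columns}
\big|\{x:\ |H_\lambda(x,t)-H^*_\lambda|>2\delta\}\big|\le\frac{16}{\gamma^2\delta^3}\|v(t)\|_2^2 .
\end{equation}
Suppose that $H_\lambda(x,t)>H_\lambda^*+2\delta$. Then $H^*_\lambda<\pi$, so $\rho_s(H_\lambda^*)\le\lambda$. There is also a height above $H^*_\lambda+2\delta$ at which $\rho>\lambda$. On $J=(H_\lambda^*+\delta,H_\lambda^*+2\delta)$ we therefore have $\rho\ge\lambda-\kappa$ and $\rho_s\le\lambda-\gamma\delta$, and hence $\theta\ge\gamma\delta/2$.

Suppose instead that $H_\lambda(x,t)<H_\lambda^*-2\delta$. Then $\rho_s(H^*_\lambda)\ge\lambda$, and $\rho\le\lambda$ at some height below $H^*_\lambda-2\delta$. In the same way, $\theta\le-\gamma\delta/2$ on $J=(H_\lambda^*-2\delta,H_\lambda^*-\delta)$.

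In both cases we integrate $v_2=-\theta-\pay q$ over $J$ and get
\[
\Big|\int_Jv_2\,dy\Big|\ge\frac{\gamma\delta^2}2-2\|q\|_\infty\ge\frac{\gamma\delta^2}4 .
\]
So $\int_0^\pi v_2^2\,dy\ge\gamma^2\delta^3/16$ for each such $x$. Integration in $x$ gives \eqref{columns}.

\emph{Step 4: the flow cannot be slow.} By \eqref{qv} there is $c_0>0$, depending only on $\rho_0$ and $\rho_s$, such that $\|v(t)\|_2\le c_0$ implies
\[
\|q(t)\|_\infty\le\frac{\gamma\delta^2}8\qquad\text{and}\qquad\frac{16\pi}{\gamma^2\delta^3}\|v(t)\|_2^2\le\delta .
\]
Suppose that $\|v(t)\|_2\le c_0$ at some time, and let $w=x_2(t)-x_1(t)$. From \eqref{areas} and \eqref{columns},
\[
|A_i-wH_i^*|\le2\delta w+\delta,\qquad i=1,2 .
\]
For $i=1$ this and the first condition in \eqref{choice} give $w\le\overline w$. Then
\[
|D|=\big|(A_1-wH_1^*)H_2^*-(A_2-wH_2^*)H_1^*\big|\le2\pi\delta(2\overline w+1),
\]
which contradicts \eqref{choice}. Hence $\|v(t)\|_2>c_0$ on all of $[0,T]$. Proposition \ref{energy} now gives $T\le\|\theta_0\|_2^2/(2\gamma c_0^2)$. Any larger number can serve as $T_0$.

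\emph{Step 5: genericity.} Condition \eqref{W} is open in the uniform norm, hence in $H^k$. Fix $\beta\in C_c^\infty(\RR)$ with $\beta(\pm1)=-2$ and $\max_{[-1,1]}\beta=-1$. The set $\mathcal S_k$ is open in $H^k$, so each of its elements is a limit of elements $\theta_0\in\mathcal S_k$ with bounded support. For such $\theta_0$ and $x_0$ large, the datum $\theta_0+\varepsilon\beta(x-x_0)$ belongs to $\mathcal S_k$ and satisfies \eqref{W} with $x_{1,2}=x_0\mp1$, for every $\varepsilon>0$. Letting $\varepsilon\to0$ proves density. The case $\theta_0=0$ gives the last assertion.
\end{proof}

\begin{rem}
The simplest example is $\rho_0=-y+\varepsilon\beta(x)$, for which $\pay\rho_0\equiv-1$. The constants in the proof show that it breaks down within a time bounded by a power of $1/\varepsilon$. In deep water, sufficiently small smooth and localized perturbations of $-y$ give global solutions that satisfy \eqref{RT} for all time \cite{E}.
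\end{rem}

\begin{rem}
There is no conflict with the stability theorems in a channel \cite{CCL,P,BMN}. Their boundary conditions make the density constant on each wall, which is a restriction of infinite codimension.
\end{rem}

\subsection{The large amplitude regime of the Muskat problem}\label{sec:muskat}

For a single interface, the conserved areas of the previous proof lead to no contradiction. We use drainage instead.

\begin{thm}\label{muskat}
There is $T_0<\infty$, depending only on $h$ and $\|f_0-h\|_2$, with the following properties.
\begin{enumerate}
\item[(i)] For every Muskat solution on $[0,T_0]$ there is a time $t_*\le T_0$ at which $0<f(x,t_*)<\pi$ for all $x$.
\item[(ii)] If $f_0$ touches the floor or the ceiling, then there is no classical Muskat solution on $[0,T_0]$ with datum $f_0$.
\end{enumerate}
\end{thm}

\begin{proof}
\emph{(i)} Let $\varepsilon\in(0,1)$ be a small absolute constant, fixed below. Let $[t_0,t_0+10]$ and $P$ be given by Lemma \ref{relax} with $T=T_0$. We can make $P$ as small as we wish by taking $T_0$ large. In the region $\{y<h\}$ we have $\theta=-\mathbf 1_E$, so we apply Lemma \ref{drain} with $g=1$. Put
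\[
r_n=2^{-n}h/4,\qquad \tau_0=\tau_1=t_0+h,\qquad \tau_{n+1}=\tau_n+2r_n\quad(n\ge1).
\]
All the $\tau_n$ are less than $t_0+3h/2<t_*:=t_0+10$. We claim that for every $n\geq0$
\begin{equation}\label{induction}
W(r_n,t)\le\varepsilon\,4^{-n}r_n\qquad\text{for }\tau_n\le t\le t_* .
\end{equation}

We first apply Lemma \ref{drain} with $r=h/2$ and $s=8P$. Condition \eqref{modulus} follows from \eqref{P}. By Proposition \ref{energy} we may take $\overline W=4\|f_0-h\|_2^2/h^2$. For $T_0$ large we get
\[
W(r_0,t)\le4e^{-h/(32P)}\,\overline W\le\varepsilon r_0/8\qquad\text{for }\tau_0\le t\le t_* .
\]
This gives \eqref{induction} for $n=0$ and, by monotonicity of $W$, for $n=1$.

Assume \eqref{induction} up to some $n\ge1$, and let $\tau_n\le t\le t_*$. We split $\theta$ according to height:
\[
\theta=\theta^{\rm in}+\sum_{j=1}^{n-1}\theta^j+\theta^{\rm out},\qquad
\theta^{\rm in}=\theta\mathbf 1_{\{y<r_{n-1}\}},\quad
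\theta^j=\theta\mathbf 1_{\{r_j\le y<r_{j-1}\}},\quad
\theta^{\rm out}=\theta\mathbf 1_{\{y\ge r_0\}} .
\]
We estimate the corresponding pressures in the layer $0\le y\le r_n$. The constants $C$ in the next three items are absolute.
\begin{itemize}
\item The function $\theta^{\rm in}$ vanishes outside a set of area at most $r_{n-1}W(r_{n-1},t)\le\varepsilon r_{n-1}^2$. By Lemma \ref{kernel}(b), $\|q[\theta^{\rm in}]\|_\infty\le C\sqrt\varepsilon\,r_n$.
\item The function $\theta^j$ vanishes outside a set of area at most $C\varepsilon4^{-j}r_j^2$, which lies at distance at least $r_j/2$ from the layer. By Lemma \ref{kernel}(b), $|\nabla q[\theta^j]|\le C\varepsilon4^{-j}$ in the layer.
\item We have $q[\theta^{\rm out}]=q-q[\theta\mathbf 1_{\{y<r_0\}}]$, so $\|q[\theta^{\rm out}]\|_\infty\le P+C\sqrt\varepsilon\,r_0$. By Lemma \ref{kernel}(c), $|\nabla q[\theta^{\rm out}]|\le C(P/r_0+\sqrt\varepsilon)$ in the layer.
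\end{itemize}
With $s=r_n/8$, these bounds add up to
\[
|q(x,y',t)-q(x,y,t)|\le C\big(\sqrt\varepsilon+P/r_0\big)\big(s+|y'-y|\big),\qquad y,y'\in[0,r_n].
\]
We fix $\varepsilon$, and then $T_0$, so that $C(\sqrt\varepsilon+P/r_0)\le1/4$. These choices do not depend on $n$. Lemma \ref{drain} with $r=r_n$ and $s=r_n/8$ gives, for $t\ge\tau_{n+1}$,
\[
W(r_{n+1},t)\le4e^{-4}\,\varepsilon4^{-n}r_n\le\tfrac18\,\varepsilon4^{-n}r_n=\varepsilon4^{-(n+1)}r_{n+1}.
\]
This proves \eqref{induction}.

Suppose that $f(x_0,t_*)=0$ for some $x_0$. Then $f(x,t_*)\le\|\pax f(t_*)\|_2|x-x_0|^{1/2}$, so $W(r_n,t_*)\ge c\,4^{-n}$ for some $c>0$ and all $n$. But \eqref{induction} says that $W(r_n,t_*)\le\varepsilon r_08^{-n}$, a contradiction. The symmetry $(f,h)\mapsto(\pi-f,\pi-h)$ preserves the equation and $\|q\|_\infty$. It yields $f(\cdot,t_*)<\pi$ at the same time $t_*$, after enlarging $T_0$.

\emph{(ii)} By (i) and symmetry, it suffices to show that a classical solution cannot detach from the floor. This was proved on the half-plane in \cite{Z1}. We give the short argument for the strip. Let $\mu(t)=\inf_xf(x,t)$ and suppose that $\mu=\mu(t)<\min\{1,h\}$. The infimum is attained at a point $x$, where $\pax f(x)=0$. Write $\tilde f=f(x-\eta)$. By \eqref{contour2},
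\[
|\pat f(x)|\le\frac1{4\pi}\int_\RR|\pax f(x-\eta)|\,\frac{2|\sinh\eta|\,\sin\mu\,\sin\tilde f}{\big(\cosh\eta-\cos(\mu-\tilde f)\big)\big(\cosh\eta-\cos(\mu+\tilde f)\big)}\,d\eta .
\]
The region $|\eta|>1$ contributes at most $C\mu$. For $|\eta|\le1$ we have $|\pax f(x-\eta)|\le C|\eta|$ and $\mu\le\tilde f\le\mu+C\eta^2$. The two factors in the denominator are at least $\eta^2/2$ and $c(\eta^2+\mu^2)$. Hence
\[
|\pat f(x)|\le C\mu+C\mu\int_{-1}^1\frac{\mu+\eta^2}{\eta^2+\mu^2}\,d\eta\le C\mu ,
\]
where $C$ depends on $\|\pax^2f\|_\infty$. (If $\mu=0$, then $\pat f(x)=0$.) So the upper right Dini derivative of $\mu$ is at most $C\mu$. Therefore $\mu(0)=0$ implies $\mu\equiv0$, which contradicts (i).
\end{proof}

\begin{rem}
The theorem applies to every interface that touches a wall, however small or large its slope. In deep water all smooth localized interfaces with slope less than one are global \cite{Cam}.
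\end{rem}

\subsection{Growth of the gradient for a single dip}\label{sec:growth}

A floor density with only one dip may fail to satisfy \eqref{W}. We do not prove finite-time breakdown in this case. We show that the only other possibility is extremely fast growth.

\begin{thm}\label{growth}
Let $\rho_0=\rho_s+\theta_0$, $\theta_0\in H^3(S)$, be negative at some point of the floor. There are $c>0$ and $T_1$, depending only on $\rho_0$ and $\rho_s$, with the following property. If $T\ge T_1$ and the solution is smooth and satisfies \eqref{RT} on $[0,T]$, then
\[
\sup_{t\le T}\|\nabla\rho(t)\|_\infty\ge\exp\big(cT^{1/8}\big).
\]
If in addition $\rho_0\le0$ on the whole floor, then
\[
\sup_{t\le T}\|\nabla\rho(t)\|_\infty\ge\exp\exp\big(cT^{1/24}\big).
\]
\end{thm}

\begin{proof}
Fix $\delta\in(0,1]$ such that $\rho_0\le-2\delta$ at some point of the floor. Denote by $W_\lambda$ the width of $\{\rho<\lambda\}$. That point stays on the floor, so by \eqref{RT}
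\begin{equation}\label{lower}
W_{-\delta}(y,t)\ge\frac{2\delta}{\|\nabla\rho(t)\|_\infty}\qquad\text{for all }y>0 .
\end{equation}
Let $[t_0,t_0+10]$ and $P=C_1T^{-1/8}$ be given by Lemma \ref{relax}.

Let $\eta\in(0,1]$ satisfy $\eta^2\ge32P$. Since $\rho_s(y)\ge-y$, we have $\theta\le y-2\eta$ on $\{\rho<-2\eta\}$. If $\rho(x,\eta,t)<-2\eta$, then $\theta\le-\eta/2$ for $\eta<y<3\eta/2$. By Proposition \ref{energy}, $W_{-2\eta}(\eta,t)\le C\eta^{-3}$. Lemma \ref{drain} with $r=g=\eta$ and $s=8P/\eta$ gives
\begin{equation}\label{first}
W_{-2\eta}(\eta/2,t)\le C\eta^{-3}e^{-\eta^2/(16P)}\qquad\text{for }t_0+2\le t\le t_0+10 .
\end{equation}
Taking $\eta=\delta/2$ and using \eqref{lower} proves the first estimate.

Now assume that $\rho_0\le0$ on the floor. Then $\rho\le0$ everywhere. Take $\eta=P^{1/3}$, with $T$ so large that $\eta\le\delta/2$ and the right side of \eqref{first} is at most $e^{-1/(20\eta)}$. For $t_0+2\le t\le t_0+10$ write $\theta=\theta^1+\theta^2+\theta^3$, where
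\[
\theta^1=\theta\mathbf 1_{\{y<\eta/2,\ \rho\ge-2\eta\}},\qquad
\theta^2=\theta\mathbf 1_{\{y<\eta/2,\ \rho<-2\eta\}},\qquad
\theta^3=\theta\mathbf 1_{\{y\ge\eta/2\}} .
\]
Let $q^j=q[\theta^j]$. We use Lemma \ref{kernel} for each piece.
\begin{itemize}
\item We have $|\theta^1|\le2\eta$. By (a), for any $s\in(0,1]$,
\[
|q^1(x,y')-q^1(x,y)|\le C\eta\log(10/s)\big(s+|y'-y|\big).
\]
By (b), $\|q^1\|_\infty\le C\eta^{3/2}$.
\item By \eqref{first} and (b), $\|q^2\|_\infty\le Ce^{-1/(40\eta)}$.
\item It follows that $\|q^3\|_\infty\le P+\|q^1\|_\infty+\|q^2\|_\infty\le C\eta^{3/2}$. By (c), $|\nabla q^3|\le C\eta^{1/2}$ for $y\le\eta/4$.
\end{itemize}
Choose $s=e^{-c_1/\eta}$, where $c_1\in(0,1/40)$ is small in terms of $\delta$. For $T$ large, the three bounds imply \eqref{modulus} with $g=\delta/2$ and $r=\eta/4$.

We apply Lemma \ref{drain} to $E=\{\rho<-\delta\}$, starting from the time $t_0+2$. We have $\theta\le-\delta/2$ on $E\cap\{y<r\}$. Since $E\subset\{\rho<-2\eta\}$, we may take $\overline W=1$. As $2r/g\le1$, we obtain
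\[
W_{-\delta}(\eta/8,t_0+3)\le4\exp\Big(-\frac\eta8\,e^{c_1/\eta}\Big).
\]
Since $\eta=C_1^{1/3}T^{-1/24}$, the second estimate follows from \eqref{lower}.
\end{proof}

\subsection{The shallow regime}\label{sec:shallow}

We close with a model in which the alternative in Theorem \ref{main} can be decided. If horizontal lengths are of order $1/\epsilon$ and times of order $1/\epsilon^2$, the vertical part of Darcy's law becomes $\epsilon^2v_2=-\pay q-\theta$. Setting $\epsilon=0$ gives the hydrostatic system
\begin{equation}\label{hydro}
\pat\rho+v\cdot\nabla\rho=0,\qquad v_1=-\pax q,\qquad\pay q=-\theta,\qquad\nabla\cdot v=0,\qquad v_2|_{\partial S}=0 .
\end{equation}

\begin{prop}
Let $\rho_0=\rho_s+\theta_0$ satisfy \eqref{RT} and be negative at some point of the floor. Every solution of \eqref{hydro} with this datum and $\theta,v\in C([0,T];H^3(S))$ satisfies \eqref{RT} on $[0,T]$. Moreover, $T$ is bounded by a constant depending only on $\rho_0$ and $\rho_s$.
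\end{prop}

\begin{proof}
From \eqref{hydro} we have $\pay v_1=\pax\rho$. Hence, along trajectories,
\[
\frac d{dt}\pay\rho=-(\pax\rho)^2-\pay v_2\,\pay\rho ,
\]
and \eqref{RT} is preserved. Since $v$ is orthogonal to $\nabla q$, we have $\int_Sv_2\theta=-\|v_1\|_2^2$. So Proposition \ref{energy} holds with $v_1$ in place of $v$.

Let $\delta$ be as in the proof of Theorem \ref{growth}. At each time there is a vertical line on which $\theta\le-\delta$ for $0<y<\delta$. Take $\phi\in C_c^\infty(0,\delta)$ with $\phi\ge0$ and $\int\phi=1$, and put $\Theta(x)=\int\theta\phi\,dy$. Then $\Theta'=-\int v_1\phi'\,dy$, and
\[
\delta^2\le\|\Theta\|_\infty^2\le\|\Theta\|_2\|\Theta'\|_2\le C\|v_1\|_2 .
\]
Thus $\|v_1\|_2$ is bounded below, and the energy inequality bounds $T$.
\end{proof}

\begin{rem}
Small perturbations evolve in a thin layer near the wall. The proposition therefore suggests that for small data the breakdown in Theorem \ref{main} is a blow-up within the stable regime. We have not proved this for \eqref{ipm}.
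\end{rem}

\end{document}
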